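\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IS}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Jc}{\mathsf{c}}
\newcommand{\Js}{\mathsf{s}}

\begin{document}

\title[Multiplicities and local $L^p$ norms on analytic surfaces]{Eigenvalue multiplicities and local $L^p$ norms of eigenfunctions on analytic surfaces}
\author{Claude}
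\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed real analytic surface other than the round sphere and the round projective plane, we prove that the Laplace eigenvalue $\lambda^2$ has multiplicity $o(\lambda)$ and that H\"ormander's bound on eigenfunctions is saturated at finitely many points at most. When the geodesic flow is periodic, both gains are powers of the eigenvalue. In particular, an analytic metric on the $2$-sphere with multiplicities $1,3,5,\ldots$ is round, which answers a question of Yau in the analytic category. The main step is to show that the first band invariant of an analytic Zoll metric is constant only if the metric is round.
\end{abstract}

\maketitle

\section{Introduction}

This article is about the surfaces on which the general upper bounds for Laplace eigenfunctions and for eigenvalue multiplicities are attained. Let $(M,g)$ be a smooth, closed and connected Riemannian surface with Gauss curvature $K$. We denote by $m(\lambda)$ the dimension of the space of solutions to
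\begin{equation}\label{e:eigen}
-\Delta_g\psi_\lambda=\lambda^2\psi_\lambda,\quad\lambda\geq 0,
\end{equation}
and, given an orthonormal basis $(\psi_{\lambda,j})_j$ of that space, we set
$$\Pi_\lambda(x):=\sum_{j=1}^{m(\lambda)}|\psi_{\lambda,j}(x)|^2.$$
This is the largest value of $|\psi_\lambda(x)|^2$ among $L^2$-normalized solutions, and its integral over $M$ is $m(\lambda)$. For $\lambda\geq1$, H\"ormander's local Weyl law~\cite{Ho68} gives
\begin{equation}\label{e:hormander}
\Pi_\lambda(x)\leq C\lambda\quad\text{and}\quad m(\lambda)\leq C\lambda,
\end{equation}
while Sogge's estimates~\cite{So88} read, for $6\leq p\leq+\infty$,
\begin{equation}\label{e:sogge}
\|\psi_\lambda\|_{L^p(M)}\leq C\lambda^{\sigma_0(p)}\|\psi_\lambda\|_{L^2(M)},\quad\sigma_0(p):=\frac12-\frac2p.
\end{equation}
On the round sphere, the eigenvalue $k(k+1)$ has multiplicity $2k+1$ and~\eqref{e:hormander} is saturated at every point. The same happens on the round projective plane, and one would like to know whether there are other examples. Yau asked in particular whether a metric on $\IS^2$ whose distinct eigenvalues have multiplicities $1,3,5,\ldots$ must be round~\cite{Ya93, Ze96}. The difficulty lies with Zoll metrics, whose geodesics are all simple, closed and of the same length. They form an infinite dimensional family~\cite{Gu76, Bes78} and their geodesic flows are conjugate to the round one. Criteria based on the measure of the closed or recurrent geodesics therefore say nothing about them.

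We show that there is no other example in the real analytic category.

\begin{theo}\label{t:main} Let $(M,g)$ be a closed, connected, real analytic surface which does not have constant positive curvature. Then $m(\lambda)=o(\lambda)$ as $\lambda\rightarrow+\infty$, and there is a finite set $\cS\subset M$ such that
$$\forall x\in M\setminus\cS,\quad\Pi_\lambda(x)=o(\lambda).$$
If moreover the geodesic flow is periodic, then there exists $\delta>0$ such that $m(\lambda)=\cO(\lambda^{1-\delta})$ and such that, for every compact set $F\subset M\setminus\cS$, every $6<p\leq+\infty$ and every solution to~\eqref{e:eigen} with $\lambda\geq1$,
$$\|\psi_\lambda\|_{L^p(F)}\leq C_F\lambda^{\sigma_0(p)-\delta\left(1-\frac6p\right)}\|\psi_\lambda\|_{L^2(M)}.$$
\end{theo}

If the $k$-th distinct eigenvalue $\lambda^2$ has multiplicity $2k+1$, the Weyl law shows that $m(\lambda)$ is comparable to $\lambda$. Hence we obtain:

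\begin{coro}\label{c:yau} A real analytic metric on $\IS^2$ whose distinct eigenvalues have multiplicities $1,3,5,\ldots$ has constant curvature.
\end{coro}

Both statements rest on a result about \emph{smooth} Zoll metrics. When the geodesics have length $2\pi$, the eigenvalues gather in clusters at bounded distance from the numbers $k(k+1)$~\cite{W77, CdV79}. We prove that these clusters cannot collapse.

\begin{theo}\label{t:zoll} Let $g$ be a smooth Zoll metric on $\IS^2$ with geodesics of length $2\pi$. Suppose that
\begin{equation}\label{e:hyp}
\text{there is no closed geodesic along which $K-1$ vanishes to infinite order.}
\end{equation}
Then there is $c>0$ such that, for $k$ large enough, the $k$-th cluster contains an eigenvalue smaller than $k(k+1)-c$ and an eigenvalue larger than $k(k+1)+c$.
\end{theo}

\begin{rema} Assumption~\eqref{e:hyp} holds for every analytic Zoll metric which is not round. We do not require any symmetry, any sign of the curvature or any proximity to the round metric.
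\end{rema}

\begin{rema}\label{r:smooth} Zelditch proved that a smooth metric with multiplicities $1,3,5,\ldots$ is a Zoll metric with a single eigenvalue in each cluster of large index~\cite{Ze96}. By Theorem~\ref{t:zoll}, its curvature is then constant to infinite order along a whole closed geodesic. We are not able to exclude non-round metrics with this property, so Yau's question remains open for them.
\end{rema}

\subsection{Earlier and related results}

\begin{itemize}
\item \textbf{Maximal multiplicities.} Duistermaat and Guillemin showed that $m(\lambda)=o(\lambda)$ when the closed geodesics have measure zero~\cite{DG75}. The closest work to ours is due to Zelditch~\cite{Ze96, Ze97}. He reduced Yau's question to Zoll metrics whose band invariants vanish, and he expressed the first invariant through integrals of curvature and Jacobi fields. The answer was known to be positive for surfaces of revolution~\cite{En92, Ze96} and on the projective plane~\cite{Ze96}, where Zoll metrics are round by Green's Theorem~\cite{Gr63}. To our knowledge, the question was open on $\IS^2$ even for analytic metrics close to the round one.
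\item \textbf{Schr\"odinger operators on the round sphere.} For $-\Delta+W$, Guillemin~\cite{Gu78} and Widom~\cite{Wi79} showed that only constant potentials keep the multiplicities of the Laplacian. Rivi\`ere~\cite{Ri20} used the Radon transform of $W$ to improve Sogge's estimates by a power of $\lambda$ near points satisfying a nondegeneracy condition. He pointed out that the first band invariant should play the same role on a Zoll surface, but that conditions on it are hard to verify. This was the starting point of the present work.
\item \textbf{Maximal growth at a point.} Sogge and Zelditch~\cite{SZ02}, and then Sogge, Toth and Zelditch~\cite{STZ11}, proved that $\Pi_\lambda(x)=o(\lambda)$ unless the recurrent directions at $x$ have positive measure. See also~\cite{Ga19}. On an analytic surface, all the geodesics through $x$ must then be closed~\cite{SZ16}. Every point of a Zoll surface meets these necessary conditions.
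\item \textbf{Polynomial improvements.} Powers of $\lambda$ have been gained for arithmetic eigenfunctions~\cite{IS95}, for joint eigenfunctions of integrable systems~\cite{GT20} and for thin spectral windows on some surfaces of revolution~\cite{Ch25, CC25}. No symmetry of the surface is assumed here.
\item \textbf{Semiclassical measures.} Maci\`a and Rivi\`ere proved that the semiclassical measures of a Zoll surface are invariant under the Hamiltonian flow of the first band invariant~\cite{MR16}. They checked that this flow is nontrivial for certain surfaces of revolution.
\end{itemize}

\subsection{Strategy of proof}

If the geodesic flow is not periodic, Theorem~\ref{t:main} follows quickly from the references above. This is done in Section~\ref{s:periodic}. On a Zoll surface, the position of the eigenvalues inside the clusters is governed by a function $q$ on the space of geodesics, the first band invariant. In Section~\ref{s:band}, we check by standard microlocal arguments that our results hold as soon as $q$ is not constant.

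Section~\ref{s:formula} gives the decomposition $8\pi q=\cA+\cB$, which is a form of Zelditch's formula. Here $\cA(\gamma)=2\pi-\int_\gamma K$, and $\cB(\gamma)$ is a quadratic form in the normal derivative of $K$ along $\gamma$. The signs matter for us, so we include a proof. Both terms have mean zero. Thus integrating over the space of geodesics gives no contradiction when $q\equiv0$.

The new ideas are in Section~\ref{s:conjugate}. We study the function $\tau$ on the unit tangent bundle which is equal to the first conjugate time minus $\pi$. Two inequalities of Sturm type show that $\cA(\gamma)<0$ forces $\tau$ to have exactly two zeros along $\gamma$, and that $\cB(\gamma)<0$ forces the transverse part of $d\tau$ to have no zero along $\gamma$ and to wind in a prescribed way. If one of these two properties held on every geodesic, the Poincar\'e--Hopf formula would show that $\{\tau=0\}$ is a closed surface of Euler characteristic $8$, and the symmetry between conjugate points would show that it is connected. This is impossible. When $q\equiv0$, the only geodesics escaping this alternative are those along which $K=1$ and $dK=0$. Assumption~\eqref{e:hyp} lets us remove them by perturbing $\tau$.

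\section{Reduction to Zoll metrics}\label{s:periodic}

We denote by $\varphi^t$ the geodesic flow on the unit tangent bundle $SM$, which we identify with the unit cotangent bundle. In this section, $(M,g)$ is real analytic.

\begin{lemm}\label{l:fibers} A closed analytic subset $\cF\subsetneq SM$ which is invariant under $\varphi^t$ contains only finitely many fibers $S_xM$.
\end{lemm}
\begin{proof} Suppose that $S_{x_j}M\subset\cF$ with $x_j\rightarrow x$ and $x_j\neq x$. Let $B$ be a small convex ball centered at $x$ and let $y\in B\setminus\{x\}$. The initial vectors of the segments from $y$ to $x_j$ belong to $\cF\cap S_yM$, and they converge. If they are eventually constant, then $y$, $x$ and all but finitely many $x_j$ lie on one diameter of $B$. There is at most one such diameter. For $y$ outside of it, $\cF\cap S_yM$ is infinite, hence equal to $S_yM$. Thus $\cF$ has nonempty interior, a contradiction.
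\end{proof}

Following~\cite{SZ16}, we call $x$ a \emph{pole} if $\varphi^T$ is the identity on $S_xM$ for some $T>0$.

\begin{prop}\label{p:aperiodic} Suppose that $\varphi^T\neq\Id$ for every $T>0$. Then $m(\lambda)=o(\lambda)$, there are finitely many poles, and $\Pi_\lambda(x)=o(\lambda)$ whenever $x$ is not a pole.
\end{prop}
\begin{proof} The set $\{(v,t):t>0,\ \varphi^t(v)=v\}$ is analytic. Differentiating its equation along a path and applying the invariant contact form, we see that $t$ is locally constant on it. Hence the periodic vectors form a countable union of proper analytic subsets of $SM$, which has measure zero. By~\cite{DG75}, the remainder in the Weyl law is $o(\lambda)$, and so is $m(\lambda)$.

The last assertion is the argument of~\cite{SZ16}, which we recall. By~\cite{STZ11, Ga19}, one has $\Pi_\lambda(x)=o(\lambda)$ if the vectors $v\in S_xM$ which are limits of their own returns to $S_xM$ form a set of measure zero. By analyticity and the Gauss Lemma, the lengths of the geodesic loops at $x$ form a discrete set, and each length is realized either by finitely many directions or by all of them. If the second case never occurs, we are done. Otherwise, let $T$ be the first such length and let $\Phi=\varphi^T|_{S_xM}$. For all but countably many directions, the returns to $S_xM$ are the iterates under $\Phi$. The circle diffeomorphism $\Phi^2$ preserves the orientation and it is conjugate to its inverse by $v\mapsto-v$. Its rotation number is therefore $0$ or $1/2$, and $\Phi^4$ has a fixed point. If $x$ is not a pole, $\Phi^4$ has finitely many fixed points, and they are the only recurrent points of $\Phi$.

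It remains to count the poles. Let $x$ be a pole with period $T$ and let $\cF$ be the set of fixed points of $f:=\varphi^T$. Let $y$ be another pole and let $v\in S_yM$ be tangent to a geodesic through $x$. Then $v\in\cF$. The periods of $x$ and $y$ are both multiples of the least period of $v$, so $f^n$ is the identity on $S_yM$ for some $n\geq1$. At a point of $S_xM$, the differential of $f$ fixes the geodesic and the vertical directions and it preserves the volume form. It is thus unipotent, and so is its conjugate $d_vf$. As in~\cite{SS74}, we write in a chart, for $v'\rightarrow v$,
$$f^n(v')-v'=\Big(\sum_{j=0}^{n-1}(d_vf)^j+o(1)\Big)(f(v')-v').$$
The sum is invertible, so $f$ and $f^n$ have the same fixed points near $v$. By analyticity, $S_yM\subset\cF$, and Lemma~\ref{l:fibers} concludes the proof.
\end{proof}

If the flow is periodic, then $M$ has finite fundamental group~\cite[Ch.~7]{Bes78}. Eigenfunctions lift to the double cover, so we may suppose that $M=\IS^2$. By a theorem of Gromoll and Grove~\cite{GG81}, all the geodesics are then simple and of the same length. \emph{From now on, $g$ is a smooth Zoll metric on $M=\IS^2$ with geodesics of length $2\pi$.}

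\section{Reduction to the first band invariant via pointwise estimates}\label{s:band}

The flow defines a free action of $\IR/2\pi\IZ$ on $SM$. We denote by $\mathsf{p}:SM\rightarrow G(M)$ the projection onto the space of oriented geodesics. According to~\cite{W77, CdV79}, there is a selfadjoint operator $P$ which commutes with $\Delta_g$, which has its spectrum in $\IZ_++\frac12$, and such that $P-\sqrt{-\Delta_g}$ is a classical pseudodifferential operator of order $-1$. Hence
\begin{equation}\label{e:cdv}
-\Delta_g=P^2-\frac14+Q,
\end{equation}
where $Q$ has order $0$ and commutes with $\Delta_g$. Its principal symbol $q\in\mathcal{C}^\infty(SM,\IR)$ is invariant under the flow, so it is also a function on $G(M)$. This is the \emph{first band invariant}. For large $\lambda$, the operator $P$ is scalar on the solutions to~\eqref{e:eigen}, equal to $k+\frac12$ say. Then $Q$ acts on them as multiplication by $e_\lambda:=\lambda^2-k(k+1)=\cO(1)$.

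The next Proposition is the core of the article. It is proved in Sections~\ref{s:formula} and~\ref{s:conjugate}.

\begin{prop}\label{p:main} The function $q$ has mean zero on $SM$, and it is analytic if $g$ is analytic. Under assumption~\eqref{e:hyp}, it does not vanish identically.
\end{prop}

To deduce Theorem~\ref{t:main}, we use that $\psi_\lambda$ is microlocalized near a level set of $q$.

\begin{lemm}\label{l:pointwise} There exist $C,N>0$ such that, for $\lambda\geq C$, $0<\epsilon\leq1$ and $x\in M$,
\begin{equation}\label{e:pointwise}
\Pi_\lambda(x)\leq C\lambda\left|\left\{v\in S_xM:|q(v)-e_\lambda|\leq2\epsilon\right\}\right|+C\epsilon^{-N}\lambda^{\frac12}.
\end{equation}
\end{lemm}
\begin{proof} Fix a linear quantization $\Op$ of the symbols which are homogeneous of degree $0$. Let $0\leq\chi\leq1$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Set $b=\chi((q-e_\lambda)/\epsilon)$ and $b'=(1-b)/(q-e_\lambda)$. Then
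$$R:=\Id-\Op(b)-\Op(b')(Q-e_\lambda)$$
has order $-1$, and each of its seminorms is bounded by a power of $\epsilon^{-1}$. For a normalized solution to~\eqref{e:eigen}, one has $\psi_\lambda=\Op(b)\psi_\lambda+R\psi_\lambda$ and, for some $N_0$,
$$\|R\psi_\lambda\|_{L^\infty}\leq C\|R\psi_\lambda\|_{H^{5/4}}\leq C\epsilon^{-N_0}\lambda^{\frac14}.$$
The microlocal version of the local Weyl law~\cite{SZ02},~\cite[\S5.2]{So14} states that, uniformly in $x$,
$$\sum_{|\lambda'-\lambda|\leq1}\sum_j|\Op(b)\psi_{\lambda',j}(x)|^2\leq C\lambda\int_{S_xM}|b|^2+C_b.$$
The constant $C_b$ comes from a stationary phase remainder, and it is bounded by $C\|b\|_{\mathcal{C}^{N_1}}^2$ for some $N_1$. This yields~\eqref{e:pointwise}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}] By Section~\ref{s:periodic}, we may suppose that $g$ is an analytic Zoll metric which is not round. By Proposition~\ref{p:main}, $q$ is analytic and not constant. Let $\cS$ be the set of points $x$ such that $q$ is constant on $S_xM$. Any two points lie on a common geodesic, so this constant does not depend on $x\in\cS$. Lemma~\ref{l:fibers}, applied to a level set of $q$, shows that $\cS$ is finite.

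Let $V$ be the generator of the rotations in the fibers of $SM$. The common zeros of the functions $V^jq$, $j\geq1$, are the fibers above $\cS$. The ring of analytic functions on $SM$ is Noetherian, so the same is true of $Vq,\ldots,V^dq$ for some $d$. Recall van der Corput's estimate: if $|f^{(j)}|\geq c>0$ on an interval, with $j\geq1$, then $|\{|f-e|\leq2\epsilon\}|\leq C_j(\epsilon/c)^{1/j}$ for every $e\in\IR$. By compactness, the measure in~\eqref{e:pointwise} is at most $C_F\epsilon^{1/d}$ for $x\in F$. Likewise, at every point of $SM$, some directional derivative of $q$ of positive order is nonzero in a chart. Hence, after increasing $d$, the set $\{|q-e|\leq2\epsilon\}\subset SM$ has volume $\cO(\epsilon^{1/d})$ uniformly in $e$.

We take $\epsilon=\lambda^{-1/(4N)}$ in~\eqref{e:pointwise}. For some $\delta>0$ independent of $F$, we find $\Pi_\lambda\leq C_F\lambda^{1-2\delta}$ on $F$ and, by integration over $M$, $m(\lambda)\leq C\lambda^{1-2\delta}$. The $L^p$ bounds follow by interpolation with the case $p=6$ of~\eqref{e:sogge}.
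\end{proof}

\section{Computing the band invariant using Jacobi fields}\label{s:formula}

Let $X$ be the geodesic vector field and let $H:=[V,X]$. Then $[H,V]=X$ and $[X,H]=KV$. The coframe $(\omega_0,\omega_1,\omega_2)$ dual to $(X,H,V)$ verifies
\begin{equation}\label{e:structure}
d\omega_0=-\omega_1\wedge\omega_2,\quad d\omega_1=\omega_0\wedge\omega_2,\quad d\omega_2=-K\omega_0\wedge\omega_1.
\end{equation}
We orient $SM$ by the Liouville form $\omega_0\wedge\omega_1\wedge\omega_2$, which is preserved by $X$, $H$ and $V$.

Along a geodesic $\gamma$, we write $K(t)$ for the curvature and $K_\perp(t)$ for its normal derivative $HK$. A \emph{Jacobi field} is a solution to $\ddot J+KJ=0$. All Jacobi fields are $2\pi$-periodic. We denote by $E(\cdot,s)$ the one with $E(s,s)=0$ and $\partial_tE(s,s)=1$, and we set
\begin{equation}\label{e:AB}
\cA(\gamma):=2\pi-\int_0^{2\pi}K(t)dt,\qquad
\cB(\gamma):=\frac16\int_0^{2\pi}\!\!\int_0^tK_\perp(t)K_\perp(s)E(t,s)^3dsdt.
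\end{equation}

\begin{prop}\label{p:formula} One has $8\pi q=\cA+\cB$. Moreover, $\cA$ and $\cB$ have mean zero on $SM$.
\end{prop}

This gives the first sentence of Proposition~\ref{p:main}, because $\cA$ and $\cB$ depend analytically on $\dot\gamma(0)$ when $g$ is analytic.

\subsection{A complex solution of the Riccati equation}\label{ss:riccati}

The surface $G(M)$ is oriented by $d\omega_0$, and its fundamental group is a quotient of $\pi_1(SM)=\IZ/2\IZ$. It is thus a sphere, and the circle bundle $\mathsf{p}$ has Euler number $\pm2$. Consequently, there is a diffeomorphism $\Psi$ from $SM$ to the unit tangent bundle of the round sphere which conjugates the two geodesic flows. Let $\tilde\omega_j$ be the pullback under $\Psi$ of the round coframe. The difference $\tilde\omega_0-\omega_0$ is the pullback of a $1$-form on $G(M)$, so Stokes' formula gives $\int\tilde\omega_0\wedge d\tilde\omega_0=\int\omega_0\wedge d\omega_0$. Thus, as in~\cite{W74}, $\Psi$ preserves the orientation and
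\begin{equation}\label{e:volume}
\operatorname{Vol}(SM)=-\int_{SM}\tilde\omega_0\wedge d\tilde\omega_0=8\pi^2=\int_{SM}K,
\end{equation}
where the last equality is the Gauss--Bonnet formula. In particular, $\cA$ has mean zero.

The form $\tilde\alpha:=\tilde\omega_2-i\tilde\omega_1$ vanishes on $X$, and its real and imaginary parts are independent. Hence
$$\tilde\alpha=f\alpha,\qquad\alpha:=\omega_2-z\omega_1,$$
for some smooth functions $f:SM\rightarrow\IC^*$ and $z:SM\rightarrow\IC\setminus\IR$. Since $d\tilde\alpha=-i\tilde\omega_0\wedge\tilde\alpha$, one has $d\alpha=\tilde\eta\wedge\alpha$ with $\tilde\eta:=-i\tilde\omega_0-df/f$. On the other hand,~\eqref{e:structure} yields
$$d\alpha=-(Xz+z^2+K)\,\omega_0\wedge\omega_1+\eta\wedge\alpha,\qquad\eta:=-z\omega_0+\mu\omega_1,\quad\mu:=Vz.$$
It follows that
\begin{equation}\label{e:riccati}
Xz+z^2+K=0,
\end{equation}
and that $\tilde\eta-\eta$ is a multiple of $\alpha$. Evaluating on $X$, we get $z=i+Xf/f$. As $\pi_1(SM)$ is finite, $f$ has a global logarithm. Therefore $z$ has integral $2\pi i$ along every geodesic, and $\operatorname{Im}z>0$.

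Along a geodesic, consider
$$Y(t):=(\operatorname{Im}z(0))^{-\frac12}\exp\int_0^tz(s)ds=:r(t)e^{i\theta(t)}.$$
By~\eqref{e:riccati}, this is a complex Jacobi field, and one has
\begin{equation}\label{e:polar}
r^2\dot\theta=1,\quad\theta(t+2\pi)=\theta(t)+2\pi,\quad E(t,s)=r(t)r(s)\sin(\theta(t)-\theta(s)).
\end{equation}
In particular, every nonzero real Jacobi field has exactly two zeros per period.

\subsection{Fourier expansion and mean value of $\cB$}

We take $\theta$ as a parameter along $\gamma$ and we set
$$\kappa(\theta):=r^5K_\perp=\sum_{j\in\IZ}\kappa_je^{ij\theta},\qquad b_j:=(j^2-1)(j^2-9).$$
Note that $b_j$ is negative only for $j=\pm2$.

\begin{lemm}\label{l:fourier} One has $\kappa_{\pm1}=\kappa_{\pm3}=0$. Equivalently, for all Jacobi fields $J_1,J_2,J_3$,
\begin{equation}\label{e:zoll}
\int_0^{2\pi}K_\perp J_1J_2J_3\,dt=0.
\end{equation}
Moreover,
\begin{equation}\label{e:B}
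\cB(\gamma)=2\pi\sum_{j\neq\pm1,\pm3}\frac{|\kappa_j|^2}{b_j}=\int_0^{2\pi}\mu^2dt,\qquad\text{and}\qquad\int_{SM}\mu^2=0.
\end{equation}
\end{lemm}
\begin{proof} Applying $V$ and $H$ to~\eqref{e:riccati}, we find
$$Hz=-(X+2z)\mu\quad\text{and}\quad(X+2z)Hz-K\mu+HK=0.$$
Thus $K_\perp=(X+2z)^2\mu+K\mu$, that is, $Y^2K_\perp=(\partial_t^2+K)(Y^2\mu)$. For every function $u$, one has $(\partial_t^2+K)(ru)=r^{-3}(\partial_\theta^2+1)u$. Writing $r\mu=\sum\mu_je^{ij\theta}$, we obtain
$$\kappa_j=-(j+1)(j+3)\mu_j.$$
Hence $\kappa_{-1}=\kappa_{-3}=0$. As $\kappa$ is real, $\kappa_1=\kappa_3=0$, and then $\mu_1=\mu_3=0$. This is~\eqref{e:zoll}, because $\kappa\,d\theta=r^3K_\perp dt$. We also get $|\kappa_j|^2=\kappa_j\kappa_{-j}=b_j\mu_j\mu_{-j}$, so the series in~\eqref{e:B} equals $\int(r\mu)^2d\theta=\int\mu^2dt$.

By~\eqref{e:polar}, $\cB(\gamma)=\int\kappa u\,d\theta$ with $u(\theta)=\frac16\int_0^\theta\kappa(s)\sin^3(\theta-s)ds$. This function is periodic and it solves $(\partial_\theta^2+1)(\partial_\theta^2+9)u=\kappa$. This gives the first equality in~\eqref{e:B}.

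For the last one, we use a complex version of Mitsumatsu's computation of the Godbillon--Vey invariant~\cite{GV71, Mi85}. From $d\alpha=\eta\wedge\alpha$, we get $\alpha\wedge d\alpha=\alpha\wedge d\eta=0$. Since $\tilde\eta-\eta$ is a multiple of $\alpha$, Stokes' formula and~\eqref{e:volume} give
$$\int_{SM}\eta\wedge d\eta=\int_{SM}\tilde\eta\wedge d\tilde\eta=8\pi^2.$$
By~\eqref{e:structure}, $\eta\wedge d\eta=(-z^2+zV\mu-2\mu^2)\,\omega_0\wedge\omega_1\wedge\omega_2$. Using~\eqref{e:riccati} and integrating by parts, we find that its integral is $\int_{SM}(K-3\mu^2)$. We conclude by~\eqref{e:volume}.
\end{proof}

\subsection{Testing on Gaussian beams}\label{ss:beams}

We now prove that $8\pi q=\cA+\cB$. In Fermi coordinates $(t,n)$ near $\gamma$, the metric reads $a^2dt^2+dn^2$, where
$$a^{-2}=1+K(t)n^2+\tfrac13K_\perp(t)n^3+a_4(t)n^4+\cO(n^5).$$
With $D=-i\partial$, one has
$$a^{\frac12}(-\Delta_g)a^{-\frac12}=D_ta^{-2}D_t+D_n^2-\tfrac12K(t)+\cO(n),$$
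where the remainder is a function. Let $\nu=k+\frac12$ and $y=\nu^{1/2}n$. After conjugation by $e^{i\nu t}$, this operator acts on functions which are smooth in $t$ and Schwartz in $y$ as
\begin{equation}\label{e:expansion}
\nu^2+2\nu(D_t+h)+\tfrac13\nu^{\frac12}K_\perp y^3+L_0+\cO(\nu^{-\frac12}),
\end{equation}
where
$$h:=\tfrac12(D_y^2+Ky^2),\qquad L_0:=D_t^2+Ky^2D_t+D_tKy^2+a_4y^4-\tfrac12K.$$

Let $U(t)$ be the unitary solution to $(D_t+h)U=0$ with $U(0)=\Id$, and let $\hat y(t):=U(t)^*yU(t)$. This is a linear combination of $y$ and $D_y$ whose coefficients are Jacobi fields, and
$$[\hat y(t),\hat y(s)]=-iE(t,s).$$
The operator $U(2\pi)$ commutes with $y$ and $D_y$, so it is scalar. The solution $Y(t)^{-1/2}e^{iz(t)y^2/2}$ shows that $U(2\pi)=-\Id$. Given a Schwartz function $\phi$, we set
$$v_0(t):=U(t)\phi,\qquad v_1(t):=-\frac i6U(t)\int_0^tK_\perp(s)\hat y(s)^3\phi\,ds.$$
By~\eqref{e:zoll}, both functions change sign after one period. Thus $\nu^{1/4}a^{-1/2}e^{i\nu t}(v_0+\nu^{-1/2}v_1)$, multiplied by a fixed cutoff in $n$, defines a smooth function $u_\nu$ on $M$. Its squared norm tends to $2\pi\|\phi\|^2$, and it concentrates microlocally on the oriented geodesic $\gamma$. Hence
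\begin{equation}\label{e:concentration}
\langle Qu_\nu,u_\nu\rangle\rightarrow2\pi q(\gamma)\|\phi\|^2.
\end{equation}

By the choice of $v_0$ and $v_1$, the terms of order $\nu$ and $\nu^{1/2}$ in~\eqref{e:expansion} cancel. So $(-\Delta_g-\nu^2)u_\nu$ is bounded in $L^2$, and by~\eqref{e:cdv} so is $(P^2-\nu^2)u_\nu$. The nonzero eigenvalues of $P^2-\nu^2$ have modulus at least $\nu$. Therefore $u_\nu$ is at distance $\cO(\nu^{-1})$ from $\ker(P-\nu)$, and $\langle(P^2-\nu^2)u_\nu,u_\nu\rangle\rightarrow0$. Comparing~\eqref{e:cdv} with~\eqref{e:expansion}, we obtain
$$2\pi\left(q(\gamma)-\tfrac14\right)\|\phi\|^2=\int_0^{2\pi}\left\langle L_0v_0+\tfrac13K_\perp y^3v_1,v_0\right\rangle dt.$$
We integrate by parts in $t$ and we use $D_tv_0=-hv_0$. As $\phi$ is arbitrary, this gives the operator identity
\begin{multline*}
2\pi\left(q(\gamma)-\tfrac14\right)\Id=\int_0^{2\pi}U(t)^*\left((h-Ky^2)^2+(a_4-K^2)y^4-\tfrac12K\right)U(t)dt\\
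-\frac i{18}\int_0^{2\pi}\!\!\int_0^tK_\perp(t)K_\perp(s)\hat y(t)^3\hat y(s)^3dsdt.
\end{multline*}
We evaluate the Weyl symbols of both sides at the origin of $T^*\IR$. Conjugation by $U(t)$ acts on symbols by a linear change of variables, so it does not affect this value. The symbol of $D_y^2y^2+y^2D_y^2$ equals $-1$ at the origin. Hence the symbol of $(h-Ky^2)^2=\frac14(D_y^2-Ky^2)^2$ equals $K/4$ there. If $\ell_1$ and $\ell_2$ are linear in $(y,D_y)$, the symbol of $\ell_1^3\ell_2^3$ equals $\frac34[\ell_1,\ell_2]^3$ at the origin. Altogether,
$$2\pi\left(q(\gamma)-\tfrac14\right)=-\frac14\int_0^{2\pi}K\,dt+\frac1{24}\int_0^{2\pi}\!\!\int_0^tK_\perp(t)K_\perp(s)E(t,s)^3dsdt.$$
This completes the proof of Proposition~\ref{p:formula}.

\begin{rema}\label{r:clusters} Theorem~\ref{t:zoll} follows from Proposition~\ref{p:main}. Indeed, $q$ then takes both signs. Applying~\eqref{e:concentration} to the projection of $u_\nu$ onto $\ker(P-\nu)$, we see that $Q$ has on this space an eigenvalue $\geq\max q-o(1)$ and an eigenvalue $\leq\min q+o(1)$.
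\end{rema}

\section{Nonvanishing of the band invariant using conjugate points}\label{s:conjugate}

It remains to prove that $\cA+\cB$ is not identically zero under assumption~\eqref{e:hyp}.

\subsection{The first conjugate time}

Given $v\in SM$, let $\Jc$ and $\Js$ be the Jacobi fields along the geodesic issued from $v$ with $\Jc(0)=\dot\Js(0)=1$ and $\dot\Jc(0)=\Js(0)=0$. Let $T(v)$ be the first positive zero of $\Js$. It is characterized by $\theta(T)=\theta(0)+\pi$, so it is smooth. We set
$$\tau(v):=T(v)-\pi,\qquad\iota(v):=\varphi^{T(v)}(v).$$
By~\eqref{e:polar}, $\iota$ is a smooth involution of $SM$ which preserves every orbit, and
\begin{equation}\label{e:odd}
\tau\circ\iota=-\tau.
\end{equation}

Put $\varrho:=-\dot\Js(T)>0$, so that $\Jc(T)=-1/\varrho$. By variation of constants, a first order change $\delta K$ of the coefficient in the Jacobi equation changes $T$ by $-\varrho^{-2}\int_0^T\delta K\,\Js^2dt$. When $v$ moves along $X$, $H$ and $V$, the change $\delta K$ equals respectively $\dot K$, $K_\perp\Jc$ and $K_\perp\Js$. We introduce
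$$w(v):=\int_0^{T(v)}K_\perp\Js^3dt.$$
Since $\partial_sE(t,s)|_{s=0}=-\Jc(t)$, one has $Xw=-3\int_0^TK_\perp\Jc\,\Js^2dt$. Moreover, $\int_0^T\dot K\Js^2dt=\varrho^2-1$. We thus find
\begin{equation}\label{e:dtau}
X\tau=\varrho^{-2}-1,\qquad(H\tau,V\tau)=\varrho^{-2}\left(\tfrac13Xw,-w\right).
\end{equation}

Given $f\in\mathcal{C}^\infty(SM,\IR)$, we say that a geodesic $\gamma\in G(M)$ is
\begin{itemize}
\item \emph{of type I} for $f$ if $t\mapsto f(\dot\gamma(t))$ has exactly two zeros per period, both simple;
\item \emph{of type II} for $f$ if the loop $t\mapsto(Hf,Vf)(\dot\gamma(t))$ avoids the origin of $\IR^2$ and has winding number $-2$ around it.
\end{itemize}
Both properties are stable under small changes of $\gamma$ and under $\mathcal{C}^1$-small changes of $f$. If a periodic function $u$ has exactly $2j$ zeros, all simple, then the loop $(\dot u,-u)$ has winding number $-j$. So, by~\eqref{e:dtau}, $\gamma$ is of type II for $\tau$ as soon as $w$ has exactly four zeros along $\gamma$, all simple.

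\subsection{Two inequalities of Sturm type}

\begin{lemm}\label{l:A} If $\cA(\gamma)\leq0$ and $K\not\equiv1$ along $\gamma$, then $\gamma$ is of type I for $\tau$.
\end{lemm}
\begin{proof} Consider the index form $I(u):=\int_0^{2\pi}(\dot u^2-Ku^2)dt$ on smooth $2\pi$-periodic functions. Jacobi fields belong to its kernel, and for any choice of the origin of time,
\begin{equation}\label{e:A-index}
\cA(\gamma)=I(\cos)+I(\sin).
\end{equation}
Let $e>0$ be the normalized ground state of $-\partial_t^2-K$ on $\IR/2\pi\IZ$. Its eigenvalue $\lambda_0$ is negative, because the kernel of this operator contains functions which change sign.

By~\eqref{e:odd}, $\tau$ vanishes somewhere along $\gamma$. Take any of its zeros as the origin of time. Then $\Js$ vanishes exactly at $0$ and $\pi$. Set $L(u):=u(0)+\varrho u(\pi)$, so that $L(\Jc)=0$. If $L(u)=0$, then $u-u(0)\Jc$ vanishes at $0$ and $\pi$. It is thus equal to $\Js\phi$ with $\phi$ smooth and periodic, and
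\begin{equation}\label{e:positive}
I(u)=\int_0^{2\pi}\Js^2\dot\phi^2dt\geq0,
\end{equation}
with equality only if $u$ is a Jacobi field. One has $L(\sin)=0$, and $\sin$ is not a Jacobi field because $K\not\equiv1$. Hence $I(\sin)>0$, and~\eqref{e:A-index} gives $I(\cos)<0$.

We now apply~\eqref{e:positive} to $u=\cos-se$, where $s:=L(\cos)/L(e)=(1-\varrho)/L(e)$:
$$0\leq I(\cos)-2s\lambda_0\langle\cos,e\rangle+s^2\lambda_0.$$
It follows that $s\langle\cos,e\rangle>0$. By~\eqref{e:dtau}, $s$ has the sign of $X\tau$ at our zero. Coming back to a fixed origin of time, we have shown that every zero $t_0$ of $\tau$ along $\gamma$ is simple, and that $\dot\tau(t_0)$ has the sign of
$$\int_0^{2\pi}\cos(t-t_0)e(t)dt.$$
As a function of $t_0$, this integral changes sign only twice per period. The signs of $\dot\tau$ at consecutive zeros alternate, so $\tau$ has exactly two zeros.
\end{proof}

\begin{rema} Testing the index form on $\cos$ and $\sin$ is a classical way to prove the Blaschke--Santal\'o inequality for centrally symmetric plane curves. Here the curve is $t\mapsto Y(t)$, and a double zero of $\tau$ replaces the symmetry.
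\end{rema}

\begin{lemm}\label{l:B} Let $\kappa\not\equiv0$ be a smooth real function on $\IR/2\pi\IZ$ such that
$$\kappa_{\pm1}=\kappa_{\pm3}=0\quad\text{and}\quad\sum_{j\neq\pm1,\pm3}\frac{|\kappa_j|^2}{b_j}\leq0.$$
Then $u(\theta):=\int_0^\pi\kappa(\theta+s)\sin^3s\,ds$ has exactly four zeros in $\IR/2\pi\IZ$, all simple. Consequently, if $\cB(\gamma)\leq0$ and $K_\perp\not\equiv0$ along $\gamma$, then $\gamma$ is of type II for $\tau$.
\end{lemm}
\begin{proof} The assumptions force $\kappa_2\neq0$. The Fourier coefficients of $u$ are $u_j=12\kappa_j/b_j$ for even $j$, and they vanish for odd $j$. Hence $u$ is $\pi$-periodic and
$$\mathcal{I}(u):=\int_0^{2\pi}\left((u'')^2-10(u')^2+9u^2\right)d\theta=2\pi\sum_jb_j|u_j|^2\leq0.$$

We claim that a smooth $\pi$-periodic function $\phi\not\equiv0$ with $\mathcal{I}(\phi)\leq0$ has no double zero. Suppose that $\phi(0)=\phi'(0)=0$. Then $\check\phi:=\phi\operatorname{sgn}(\sin\theta)$ belongs to $H^2(\IR/2\pi\IZ)$ and $\mathcal{I}(\check\phi)=\mathcal{I}(\phi)\leq0$. Only odd frequencies occur in $\check\phi$, and $b_j>0$ for odd $j\neq\pm1,\pm3$. So $\check\phi$ is a trigonometric polynomial. As $\phi$ and $\check\phi$ are both smooth, they vanish to infinite order at $0$. Thus $\check\phi\equiv0$, which proves the claim.

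Now multiply the coefficients $u_j$ with $j\neq\pm2$ by a parameter $s\in[0,1]$. The resulting functions are nonzero and they verify $\mathcal{I}\leq0$. Their zeros are therefore simple, and their number does not depend on $s$. It equals four when $s=0$.

The last assertion follows from~\eqref{e:B}, since~\eqref{e:polar} gives $w=r^3u(\theta)$ along $\gamma$.
\end{proof}

\subsection{A topological obstruction}

\begin{prop}\label{p:topology} Let $f\in\mathcal{C}^\infty(SM,\IR)$ verify $f\circ\iota=-f$. Then some geodesic is neither of type I nor of type II for $f$.
\end{prop}
\begin{proof} Suppose the contrary. Then $0$ is a regular value of $f$. Hence $N:=\{f\geq0\}$ is a compact $3$-manifold with boundary $\Sigma:=\{f=0\}$.

\emph{Step 1: $\Sigma$ is connected.} Consider the graph whose vertices are the components of $SM\setminus\Sigma$ and whose edges are the components of $\Sigma$. It is a tree, because $SM$ is connected and has finite fundamental group. The involution $\iota$ acts on this tree. Every component $\Omega$ of $SM\setminus\Sigma$ contains a critical point of $f$. The geodesic through this point is not of type II, so it is of type I. Along it, $\{f\neq0\}$ consists of two adjacent arcs, which are exchanged by $\iota$. Thus every vertex $\Omega$ is joined to $\iota(\Omega)$ by an edge, and $\iota$ reverses this edge. An automorphism of a tree which reverses an edge exchanges the two sides of that edge, so it cannot reverse another one. Hence there is only one edge.

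\emph{Step 2: $\chi(N)$ is the index of a $1$-form on a part of $G(M)$.} For $v\in SM$, we identify $T^*_{\mathsf{p}(v)}G(M)$ with the span of $\omega_1(v)$ and $\omega_2(v)$. In this way, $\omega_1$ and
$$\beta:=(Hf)\,\omega_1+(Vf)\,\omega_2$$
become maps from $SM$ to $T^*G(M)$ which cover $\mathsf{p}$. Choose a compact surface with boundary $D\subset G(M)$, made of geodesics of type I, whose interior contains all the geodesics which are not of type II. For $\gamma\in D$, let $\sigma(\gamma)\in SM$ be the zero of $f$ along $\gamma$ at which $Xf>0$. This is a smooth section of $\mathsf{p}$ over $D$. The $1$-form $\beta\circ\sigma$ on $D$ does not vanish on $\partial D$. We denote by $\mathsf{n}$ the algebraic number of its zeros.

The gradient of $f$ points into $N$ along $\Sigma$, and $N$ has odd dimension. By the Poincar\'e--Hopf formula, the algebraic number of zeros of $df=(Xf)\omega_0+\beta$ in $N$ is $-\chi(N)$. All these zeros lie above the interior of $D$. Moreover, $N\cap\mathsf{p}^{-1}(D)$ is diffeomorphic to $D\times[0,1]$, with $D\times\{0\}$ corresponding to $\sigma(D)$. One has $Xf>0$ on $D\times\{0\}$, $Xf<0$ on $D\times\{1\}$, and $\beta\neq0$ on $\partial D\times[0,1]$. Without creating zeros on the boundary, we can therefore deform $(Xf,\beta)$ into
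$$(\gamma,s)\in D\times[0,1]\mapsto\left(1-2s,\ \beta\circ\sigma(\gamma)\right).$$
The algebraic number of zeros of this section is $-\mathsf{n}$. Hence $\chi(N)=\mathsf{n}$.

\emph{Step 3: $\mathsf{n}=4$.} By~\eqref{e:structure}, a fixed nonzero covector in $T^*_\gamma G(M)$ reads $\dot J\omega_1-J\omega_2$ along $\gamma$, where $J$ is a nonzero Jacobi field. As $J$ has two zeros, this covector has winding number $-1$ in the moving frame $(\omega_1,\omega_2)$. In the same frame, $\omega_1$ has winding number $0$, and $\beta$ has winding number $-2$ if $\gamma$ is of type II. Seen as loops in the fixed plane $T^*_\gamma G(M)$, oriented by $(\omega_1,\omega_2)$, they have therefore winding numbers $+1$ and $-1$ respectively.

Extend $\sigma$ to a continuous section of $\mathsf{p}$ over $G(M)$ minus finitely many points of $G(M)\setminus D$. The $1$-form $\omega_1\circ\sigma$ has no zero, so its indices at these points add up to $\chi(G(M))=2$. By the previous paragraph, $\beta\circ\sigma$ has the opposite index at each of these points, and it has no zero outside $D$. The Poincar\'e--Hopf formula for $\beta\circ\sigma$ now reads $\mathsf{n}-2=2$.

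We conclude that $\chi(\Sigma)=2\chi(N)=8$. A closed connected surface has Euler characteristic at most $2$, so this contradicts Step 1.
\end{proof}

\subsection{Geodesics along which the metric is round}

Suppose now that $\cA+\cB\equiv0$ and that~\eqref{e:hyp} holds. Consider the closed set
$$Z:=\left\{\gamma\in G(M):K\equiv1\ \text{and}\ K_\perp\equiv0\ \text{along}\ \gamma\right\}.$$
Then
\begin{equation}\label{e:dichotomy}
\text{every $\gamma\notin Z$ is of type I or of type II for $\tau$.}
\end{equation}
Indeed, if $\cA(\gamma)<0$, Lemma~\ref{l:A} applies. If $\cB(\gamma)<0$, Lemma~\ref{l:B} applies. If $\cA(\gamma)=\cB(\gamma)=0$, one of the two applies because $\gamma\notin Z$.

Let $\gamma_0\in Z$. By~\eqref{e:hyp}, one has in Fermi coordinates
$$K=1+\rho(t)n^d+\cO(n^{d+1}),\qquad d\geq2,\quad\rho\not\equiv0.$$
Choose a smooth family $(v_\zeta)$ of unit vectors, indexed by small $\zeta\in\IR^2$, with $v_0=\dot\gamma_0(0)$ and with partial derivatives $H$ and $V$ at $\zeta=0$. The geodesics $\gamma_\zeta$ issued from $v_\zeta$ form a chart of $G(M)$, and $(\zeta,t)\mapsto\dot\gamma_\zeta(t)$ gives coordinates on $SM$ near the orbit of $v_0$.

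\begin{lemm}\label{l:local} There exist $c,C>0$ such that, for small $\zeta\neq0$, the geodesic $\gamma_\zeta$ does not belong to $Z$, it is of type II for $\tau$, and along it
$$|\tau|+|X\tau|\leq C|\zeta|^d,\qquad|H\tau|+|V\tau|\geq c|\zeta|^{d-1}.$$
\end{lemm}
\begin{proof} The point $\gamma_\zeta(t)$ has Fermi coordinates $(t,\zeta_1\cos t+\zeta_2\sin t)+\cO(|\zeta|^2)$. Hence, along $\gamma_\zeta$,
$$K=1+\cO(|\zeta|^d),\qquad K_\perp=\kappa^\zeta+\cO(|\zeta|^d),\qquad\kappa^\zeta(t):=d\,\rho(t)(\zeta_1\cos t+\zeta_2\sin t)^{d-1}.$$
The function $\kappa^\zeta$ is homogeneous of degree $d-1$ in $\zeta$, and it is not identically zero for $\zeta\neq0$. In particular, $\gamma_\zeta\notin Z$. For any origin on $\gamma_\zeta$, the fields $\Jc$ and $\Js$ differ from $\cos$ and $\sin$ by $\cO(|\zeta|^d)$ in the $\mathcal{C}^1$ norm. With~\eqref{e:dtau}, this gives the bound on $\tau$ and $X\tau$. By~\eqref{e:A-index}, it also gives
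$$\cB(\gamma_\zeta)=-\cA(\gamma_\zeta)=-I(\cos-\Jc)-I(\sin-\Js)=\cO(|\zeta|^{2d}).$$

We now identify the leading terms as $\zeta\rightarrow0$. In degree $d-1$, equation~\eqref{e:zoll} shows that the Fourier coefficients of $\kappa^\zeta$ of order $\pm1$ and $\pm3$ vanish. In degree $2d-2$, the last estimate shows that
$$0=\frac16\int_0^{2\pi}\!\!\int_0^t\kappa^\zeta(t)\kappa^\zeta(s)\sin^3(t-s)dsdt=2\pi\sum_{j\neq\pm1,\pm3}\frac{|\kappa^\zeta_j|^2}{b_j}.$$
By Lemma~\ref{l:B}, the function $u^\zeta(t):=\int_0^\pi\kappa^\zeta(t+s)\sin^3s\,ds$ has exactly four zeros, all simple, for every $\zeta\neq0$. By homogeneity and compactness, $|u^\zeta|+|\dot u^\zeta|\geq c'|\zeta|^{d-1}$ for some $c'>0$. Finally,~\eqref{e:dtau} and the integral expressions of $w$ and $Xw$ give
$$(H\tau,V\tau)=\left(\tfrac13\dot u^\zeta,-u^\zeta\right)+\cO(|\zeta|^d),$$
which proves the remaining assertions.
\end{proof}

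\subsection{The conclusion}

By Lemma~\ref{l:local}, the points of $Z$ are isolated, so $Z$ is finite. Let $\phi_0\in\mathcal{C}^\infty(SM,\IR)$ be equal to $\cos t$ along each geodesic of $Z$. We set
$$\phi:=\tfrac12(\phi_0-\phi_0\circ\iota),\qquad f_\epsilon:=\tau+\epsilon\phi.$$
Then $f_\epsilon\circ\iota=-f_\epsilon$. Along the geodesics of $Z$, $\iota$ is the translation by $\pi$, so $\phi=\cos t$ there. We check that, for small $\epsilon>0$, every geodesic is of type I or of type II for $f_\epsilon$.

Near $\gamma_0\in Z$, fix $r_0>0$ such that Lemma~\ref{l:local} holds for $0<|\zeta|\leq r_0$. Define $r_\epsilon$ by $r_\epsilon^{d-1/2}=\epsilon$.
\begin{itemize}
\item If $|\zeta|\leq r_\epsilon$, then $|\tau|+|X\tau|=o(\epsilon)$ along $\gamma_\zeta$. So $\epsilon^{-1}f_\epsilon$ is $\mathcal{C}^1$-close to $\cos t$ along $\gamma_\zeta$, which is of type I.
\item If $r_\epsilon\leq|\zeta|\leq r_0$, then $|H\tau|+|V\tau|\geq c\epsilon r_\epsilon^{-1/2}$. This is much larger than $\epsilon\|\phi\|_{\mathcal{C}^1}$, so $\gamma_\zeta$ remains of type II.
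\item The geodesics lying outside all the disks $\{|\zeta|<r_0\}$ form a compact subset of $G(M)\setminus Z$. For them, we use~\eqref{e:dichotomy} and the stability of the two types.
\end{itemize}
This contradicts Proposition~\ref{p:topology}. Hence $q\not\equiv0$. Proposition~\ref{p:main} is proved, and so are Theorems~\ref{t:main} and~\ref{t:zoll}.

\section{Final comments}

\subsection{Relaxing assumption~\eqref{e:hyp}}

This assumption enters only through Lemma~\ref{l:local}. By Remark~\ref{r:smooth}, Corollary~\ref{c:yau} thus holds in every quasianalytic class which is stable under differentiation. If $K-1$ is flat along $\gamma_0$, the functions $K_\perp$ on nearby geodesics may concentrate, after normalization, near a pair of conjugate points. Lemma~\ref{l:B} has no uniform version in that regime, and we do not know how to perturb $\tau$.

\subsection{Sharpness}

The set $\cS$ cannot be removed from Theorem~\ref{t:main}. On a sphere of revolution, Zoll or not, the invariant eigenfunctions saturate~\eqref{e:hormander} at the two poles~\cite{SZ02}. Our exponent $\delta$ depends on the order of vanishing of the derivatives of $q$, and we made no attempt to optimize it.

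\subsection{Semiclassical measures}

On the round sphere, every invariant probability measure is a semiclassical measure~\cite{JZ99}. On a Zoll surface, a geodesic charged by a semiclassical measure must be a critical point of $q$~\cite{MR16}. By Proposition~\ref{p:main}, such geodesics lie in a proper analytic subset of $G(M)$ for every analytic Zoll metric which is not round.

\subsection{Schr\"odinger operators}

For $-\Delta_g+W$, the function $q$ is replaced by its sum with the Radon transform of $W$. The argument of Section~\ref{s:band} applies whenever this sum is analytic and not constant. A potential may cancel $q$, so a rigidity theorem for pairs $(g,W)$ would have to involve the next band invariants.

\subsection{The higher dimensional case}

One may ask whether an analytic manifold of dimension $n$ with $m(\lambda)\neq o(\lambda^{n-1})$ has to be locally symmetric; see~\cite{Ze96} for related questions. Section~\ref{s:conjugate} relies on the scalar Jacobi equation and on the classification of surfaces, so it does not apply when $n\geq3$.

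\end{document}
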